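\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Ht}{\mathsf H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\adj}{adj}
\title[Eigenfunctions on four-tori and energy on spheres]{Sharp bounds for eigenfunctions on four-dimensional tori and threefold additive energy on spheres}
\author{Claude}
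\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove Bourgain's discrete restriction conjecture in dimension four.
On every flat four-torus, an eigenfunction of frequency $\lambda$ satisfies
$\|F\|_4\le C_\eps\lambda^\eps\|F\|_2$, and the conjectured bounds follow
for all $p$. In dimension three we prove $J_3(P)\le C_\eps|P|^{3+\eps}$ for
the threefold additive energy of every lattice sphere $P$. This gives the
conjecture on $\T^3$ for $p\ge12$, and for all $p$ when the Fourier
coefficients have equal size. We also obtain the expected upper bound for
lattice points in spherical caps. The proofs count integer points on
varieties by means of their short tangent vectors, and rest on Vojta's
height inequality, recently proved by OpenAI.
\end{abstract}
\maketitle

\section{Introduction}
Let $P_{d,n}=\{z\in\Z^d:|z|^2=n\}$ and $\lambda=\sqrt n$. The eigenfunctions
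of $-\Delta$ on $\T^d=\R^d/\Z^d$ with eigenvalue $4\pi^2\lambda^2$ are the sums
\[
 F(x)=\sum_{z\in P_{d,n}}a_ze^{2\pi iz\cdot x}.
\]
For $d\ge3$, the discrete restriction conjecture of Bourgain \cite{B93},
in the form of \cite[Conjecture~2.6]{BD}, predicts that
\begin{equation}\label{eq:conj}
 \|F\|_p\le C_\eps\lambda^\eps\bigl(1+\lambda^{\frac{d-2}2-\frac dp}\bigr)\|F\|_2
 \qquad(2\le p\le\infty,\ \eps>0).
\end{equation}
The critical exponent is $p=2d/(d-2)$. We first settle the case $d=4$.

\begin{theorem}\label{thm:four}
Let $\mathcal M$ be a flat torus of dimension four and let $\eps>0$.
If $-\Delta F=4\pi^2\lambda^2F$ on $\mathcal M$ and $\lambda\ge1$, then
\begin{equation}\label{eq:four}
 \|F\|_p\le C_{\mathcal M,\eps}\lambda^\eps(1+\lambda^{1-4/p})\|F\|_2
 \qquad(2\le p\le\infty).
\end{equation}
In particular, $\|F\|_4\le C_{\mathcal M,\eps}\lambda^\eps\|F\|_2$.
\end{theorem}

On $\T^4$, take $n$ odd and all $a_z=1$. Then
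$|F|\gg|P_{4,n}|=8\sum_{e\mid n}e$ on a ball of radius $c/\lambda$.
Hence the exponent in \eqref{eq:four} is sharp, and the factor
$\lambda^\eps$ cannot be replaced by a constant at $p=4$.

For a finite set $S\subset\Z^d$, put $f_S(x)=\sum_{z\in S}e^{2\pi iz\cdot x}$ and
\[
 J_k(S)=\|f_S\|_{2k}^{2k}
 =\#\{(z_1,\ldots,z_{2k})\in S^{2k}:z_1+\cdots+z_k=z_{k+1}+\cdots+z_{2k}\}.
\]
Xie and Zhang \cite{XZ} found the order of $J_3$ on lattice circles.
The next theorem is the counterpart for spheres, where $p=6$ is the critical
exponent.

\begin{theorem}\label{thm:three}
For every $n\ge1$ and $\eps>0$,
\begin{equation}\label{eq:three}
 J_3(P_{3,n})\le C_\eps|P_{3,n}|^{3+\eps}.
\end{equation}
\end{theorem}

The exponent $3$ cannot be lowered, because of the diagonal solutions.
Corollary~\ref{cor:three} deduces \eqref{eq:conj} on $\T^3$ for $p\ge12$,
and for all $p$ when the $|a_z|$ are equal. We do not prove the full
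conjecture on $\T^3$, and we do not treat $d\ge5$.

The counting principle behind the proofs may be of independent interest.

\begin{theorem}\label{thm:tangent}
Let $f_1,\ldots,f_r\in\Q[y_1,\ldots,y_m]$ have degrees at most $\Delta$.
Let $H\ge2$, let $K\subset[-H,H]^m$ be a symmetric convex body, and let
$\Y\subset\Z^m$ be a set of common zeros of the $f_i$ with $\Y-\Y\subset K$. Put
\[
 \tau(y)=\#\{v\in\Z^m\cap K:\nabla f_i(y)\cdot v=0\text{ for all }i\}.
\]
Then, for every $\eps>0$,
\begin{equation}\label{eq:tangent}
 \sum_{y\in\Y}\frac1{\tau(y)}\le C_{m,\Delta,\eps}H^\eps.
\end{equation}
\end{theorem}

All three theorems use Vojta's height inequality, stated below as
Theorem~\ref{thm:vojta}. It was proved in the December 2026 preprint
\cite{OAI}, and we use it as a black box. Without that preprint, our results
are consequences of Vojta's Main Conjecture over $\Q$. We make no claim
that the constants are effective.

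\subsection{Background and related work}
In dimension two, the uniform $L^4$ bound is classical \cite{Zy}.
Xie and Zhang \cite{XZ} reached every $p<6$, and L.~Zhang and W.~Zhang
\cite{ZZ} then used \cite{OAI} to reach every finite $p$.
Radomskii \cite{Ra} applied the same inequality to short arcs of circles.
Those arguments use the multiplicative structure of a circle.

Bourgain and Demeter \cite[Theorem~2.7]{BD} proved \eqref{eq:conj} for
$p\le2(d+1)/(d-1)$, and for $p\ge2(d-1)/(d-3)$ when $d\ge4$. On $\T^4$ this
leaves the range $10/3<p<6$. Pezzi \cite{Pe} removed the factor
$\lambda^\eps$ for $d\ge5$ and $p>2d/(d-4)$.

At $p=4$, Theorem~\ref{thm:four} says that
$J_2(A)\le C_\eps n^\eps|A|^2$ for all $A\subset P_{4,n}$.
Bourgain and Demeter \cite{BD45} obtained the exponent $7/3$ by incidence
geometry, and Mudgal \cite{Mu} lowered it to $7/3-1/2766$.
Integer points of the paraboloid in $\R^4$ attain $7/3$, so curvature alone
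cannot give the exponent $2$. This differs from surfaces in $\R^3$, treated
by Jing and Wu \cite{JW}.

The energy $J_3(P_{3,n})$ governs part of the nodal area variance of
arithmetic random waves. In that setting Benatar and Maffucci \cite{BM}
proved \eqref{eq:three} with exponent $11/3$ in place of $3$.

\subsection{Arithmetic of lattice spheres}
Deriving uniformity in a family from a Diophantine statement on its fiber
powers is an idea of Caporaso, Harris and Mazur \cite{CHM}. It was used for
integral points by Abramovich \cite{Ab}, and with logarithmic differentials
in \cite{ZZ}. The use of Vojta's inequality on blowups appears in
Silverman \cite{Sil} and McKinnon \cite{McK}. We apply these ideas to show
that an integer point with no short integer tangent vector is essentially
isolated. The remaining work is geometry of numbers.

In dimension four, an additive quadruple is a rectangle with sides $u$ and
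$w$. If one side is fixed, the opposite side moves on a quadric surface, which
may contain many lattice points. We compute its tangent lattice at every
place, and find only $\lambda^\eps$ rectangles for which the moving side has
the smaller projective height. Every rectangle arises in this way from one of
its sides.

In dimension three, Theorem~\ref{thm:tangent} reduces the problem to
counting tangent vectors of six-point relations. Poisson summation expresses
this count through points at which a linear phase is stationary on the
sphere. A second application of Theorem~\ref{thm:tangent} bounds the number
of stationary points by the degeneracy of a Hessian. We control that degeneracy
with a symplectic lattice, in the manner of Davenport's lemma on symmetric
linear forms \cite{Dav}.

\subsection{Organization}
Section~\ref{sec:prelim} states the results that we quote.
Theorems~\ref{thm:tangent}, \ref{thm:four} and~\ref{thm:three} are proved in
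Sections~\ref{sec:tangent}, \ref{sec:four} and~\ref{sec:three}.
Section~\ref{sec:app} contains the applications.

\section{Preliminaries}\label{sec:prelim}
We write $X\ll Y$ for $X\le CY$. We write $X\lesssim Y$ if
$X\le C_\eps H^\eps Y$ for every $\eps>0$, where $H$ is the size parameter
in use. Varieties are defined over $\Q$. For affine varieties of bounded
degree in $\A^m$, the components, singular loci, linear projections and
critical loci of those projections have bounded degree. Their ideals are
generated in bounded degree.

\subsection{Lattices and quadratic forms}
Let $\Lambda$ be a lattice of rank $m$, and let $s_1\le\cdots\le s_m$ be its
successive minima for a symmetric convex body $K$. We use the following
facts from \cite{Cas}, with constants depending on $m$:
\[
 \#(\Lambda\cap K)\asymp\prod_a\max(1,s_a^{-1}),\qquad
 \Bigl\|\sum_ay_ae_a\Bigr\|_K\asymp\max_as_a|y_a|\quad(y\in\R^m),
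\]
where $(e_a)$ is a reduced basis. In particular, dilating $K$ by $t\ge1$
multiplies the count by $O(t^m)$. For the Euclidean norm, the minima of the
dual lattice satisfy $s_as^*_{m+1-a}\asymp1$.

The next lemma goes back to Venkov and Pall.

\begin{lemma}[{\cite[Proposition~3.4]{ELMV}}]\label{lem:pall}
Fix a nondegenerate integral ternary form $Q$. Let
$a_1X^2+a_2XY+a_3Y^2$ be a nondegenerate integral form with $|a_i|\le H$, and
let $f^2$ be the largest square dividing $a_1,a_2,a_3$. Modulo
$\mathrm{SO}_Q(\Z)$, this form has $\lesssim f$ representations by $Q$.
\end{lemma}

\subsection{Heights and positivity}
We use Weil heights $h_D$ and local Weil functions $\lambda_{D,v}$ as in
\cite{BG}. The following is a special case of \cite[Theorem~A]{OAI}, which
proves \cite[Conjecture~2.3]{Vo}. We need only rational points and the
untruncated counting function.

\begin{theorem}[Vojta's inequality]\label{thm:vojta}
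Let $X/\Q$ be smooth, projective and geometrically integral. Let $D$ be a
reduced simple normal crossings divisor, $A$ an ample divisor, and $\eta>0$.
For all $P\in X(\Q)$ outside a proper closed subset,
\[
 h_{K_X+D}(P)\le\sum_{p<\infty}\lambda_{D,p}(P)+\eta h_A(P)+O(1).
\]
\end{theorem}

We also need a standard consequence of weak positivity. See
\cite[Theorem~1.1]{Fu} and \cite[Theorem~3.4]{CP}.

\begin{lemma}\label{lem:positive}
Let $\pi:X\to B$ be a surjective morphism of smooth projective varieties in
characteristic zero, with connected fibers. Let $D$ be a reduced simple normal
crossings divisor. If $K_X+D$ has a nonzero section on the general fiber,
then $K_X+D-\pi^*K_B$ is pseudoeffective.
\end{lemma}

If $L$ is pseudoeffective, then $L+\eta A$ is big for rational $\eta>0$.
Hence $h_L\ge-\eta h_A-O(1)$ outside a proper closed subset.

\section{Proof of Theorem~\ref{thm:tangent}}\label{sec:tangent}
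This section establishes two propositions, both of which are used again later.
For a smooth rational point $y$ of $W\subset\A^m$, a full-rank lattice
$\Lambda\subset\Z^m$ and a symmetric convex body $K$, put
\begin{equation}\label{eq:theta}
 \Theta(y)=\frac{\vol(T_yW\cap K)}{\covol(T_yW\cap\Lambda)}.
\end{equation}

\begin{proposition}\label{prop:covolume}
Let $W\subset\A^m$ be irreducible, of positive dimension and degree at most
$\Delta$, and let $K\subset[-H,H]^m$. Let $\Y\subset W(\Z)$ consist of smooth
points with $\Theta(y)\le H^{-\eps}$, and suppose that
$\Y-\Y\subset\Lambda\cap K$. Then $\Y$ lies in a proper subvariety of $W$ of
degree $O_{m,\Delta,\eps}(1)$.
\end{proposition}

\begin{proposition}\label{prop:curves}
A curve of degree at most $\Delta$ which lies on an ellipsoid in $\R^m$ has
$O_{m,\Delta,\eps}(H^\eps)$ integer points in $[-H,H]^m$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:tangent}]
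We may assume that $H$ is large. Since $1\le\tau(y)\ll H^m$, it suffices to
show that $\lesssim\tau$ points satisfy $\tau(y)\le\tau$.

For such a point, let $V_y$ be the set of nonzero integer vectors in
$H^\eps K$ orthogonal to all $\nabla f_i(y)$. Choose a prime
$\ell\asymp H^{m\eps}\tau$ exceeding $2|V_y|$ for all these points.
No $v\in V_y$ is divisible by $\ell$, since otherwise
$v/\ell,2v/\ell,\ldots,v$ would all belong to $V_y$.
For uniformly random $\xi\in(\Z/\ell)^m$, the lattice
$\Lambda=\{v:\xi\cdot v\equiv0\}$ therefore misses $V_y$ with probability at
least $1/2$. Fix $\xi$ for which this happens for at least half of the points,
and divide those points among the cosets of $\Lambda$.

Let $W$ be any irreducible subvariety of the zero set, of positive dimension.
If one of the chosen points $y$ is smooth on $W$, then $T_yW\cap H^\eps K$
contains no nonzero vector of $\Lambda$. Minkowski's theorem gives
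$\Theta(y)\ll H^{-\eps}$. Apply Proposition~\ref{prop:covolume} repeatedly,
passing to components and singular loci. Each step lowers the dimension and
keeps the degree bounded. Thus each coset contains $O(1)$ chosen points, and
the total is $O(\ell)$.
\end{proof}

\subsection{Fiber powers}
Let $W_j\subset\A^m$ be geometrically integral, of fixed positive dimension and
bounded degree. Let $H_j\to\infty$ and $\Y_j\subset W_j(\Z)\cap[-H_j,H_j]^m$.
Call $(\Y_j)$ \emph{dense} if, for every $e$ and all large $j$, each polynomial
of degree at most $e$ vanishing on $\Y_j$ vanishes on $W_j$.

Suppose that $(\Y_j)$ is dense. The ideal of $W_j$ is generated by its part of
degree at most some fixed $e$, which is a point $b_j$ of a Grassmannian. This
part is cut out by evaluation at boundedly many points of $\Y_j$, so $b_j$ has
height $O(\log H_j)$. Pass to a subsequence such that the $b_j$ lie in an
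irreducible variety and eventually leave every proper closed subset of it.
Let $\bar B$ be a smooth projective model of this variety. For every divisor
$E$ on $\bar B$ and all large $j$,
\begin{equation}\label{eq:base}
 |h_E(b_j)|\ll_E\log H_j.
\end{equation}
Over a sufficiently small affine open set $B\subset\bar B$, the universal zero
scheme $\mathcal W\subset B\times\A^m$ is flat with geometrically integral
fibers, and $\mathcal W_{b_j}=W_j$.

Write points of the $M$th fiber power of $\mathcal W$ as $(b;y_1,\ldots,y_M)$.
A \emph{model} is a smooth projective variety $X$ birational to this fiber
power with the following properties. The projection $\pi:X\to\bar B$ and all
coordinates $y_{i,a}:X\to\mathbb P^1$ are morphisms. The reduced union $D$ of
the poles of the $y_{i,a}$ has simple normal crossings. Models exist by
resolution of singularities.

\begin{lemma}\label{lem:fiber}
Let $X$ be a model and $Z\subsetneq X$ a closed subset. Let
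$\Y_j'\subset\Y_j$ form a dense sequence. For all large $j$, there is a point
$P_j=(b_j;y_1,\ldots,y_M)\notin Z$ with $y_i\in\Y_j'$ and
\begin{equation}\label{eq:upper}
 h_{K_X+D}(P_j)\le\log H_j.
\end{equation}
\end{lemma}
\begin{proof}
Enlarge $Z$ so that $X\setminus Z$ is an open subset of the fiber power.
For an ample divisor $A$, all points of the stated form outside $Z$ satisfy
$h_A(P_j)\le C\log H_j$, with $C$ depending on $X$. Add to $Z$ the exceptional
set of Theorem~\ref{thm:vojta} for $\eta=1/(2C)$.

Choose a nonzero regular function $\Psi$ on the fiber power which vanishes
on the complement of $X\setminus Z$. For large $j$, the polynomial
$\Psi(b_j;\cdot)$ does not vanish identically on $W_j^M$. Its degree is
bounded. By density, applied to one variable at a time, it is nonzero at a
point of $(\Y_j')^M$. The $y_{i,a}$ are integers at this point, and $D$ is
bounded by the sum of their polar divisors. Hence
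$\sum_p\lambda_{D,p}(P_j)\le O(1)$, and Theorem~\ref{thm:vojta} gives
\eqref{eq:upper}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:covolume}}
\begin{proof}
Translate a point of $\Y$ to the origin and use coordinates in a reduced basis
of $\Lambda$. Then $\Lambda=\Z^m$, and $K$ is comparable to a box
$\prod_a[-R_a,R_a]$ with $R_a\ll H$. If $R_a$ is smaller than a suitable
constant, then $y_a=0$ on $\Y$. In that case either we are done, or $y_a=0$ on
$W$ and we may replace $R_a$ by $1$. So assume $R_a\gg1$ for all $a$.
Let $k=\dim W$, and let $(p_I(y))_{|I|=k}$ be the primitive integer Pl\"ucker
vector of $T_yW$. With $R_I=\prod_{a\in I}R_a$, the hypothesis gives
\begin{equation}\label{eq:plucker}
 \max_I|p_I(y)|/R_I\gg H^\eps\qquad(y\in\Y).
\end{equation}

If the proposition fails, there is a dense sequence $(W_j,\Y_j,H_j)$ of such
data. Each $W_j$ is geometrically integral, since it has a smooth rational
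point. Fix a nonzero rational top form $\beta$ on $\bar B$, with polar divisor
$E$. Let $X$ be a model. For $\mathbf I=(I_1,\ldots,I_M)$ with $|I_i|=k$, put
\[
 \omega_{\mathbf I}=\pi^*\beta\wedge\bigwedge_{i=1}^M\bigwedge_{a\in I_i}dy_{i,a}.
\]
Near a pole of $y_{i,a}$, the form $dy_{i,a}/y_{i,a}$ has logarithmic poles
along $D$. Hence $\omega_{\mathbf I}$ is a regular section of
\[
 K_X+D+\pi^*E+\sum_i\sum_{a\in I_i}y_{i,a}^*(\infty).
\]
Fix an adelic metric on $K_X+D$. There are constants $c_v$, almost all zero
and independent of $j$, such that
\begin{equation}\label{eq:local}
 \log\|\omega_{\mathbf I}(P)\|_v\le\lambda_{E,v}(b)
 +\sum_i\sum_{a\in I_i}\log^+|y_{i,a}|_v+c_v.
\end{equation}

Take $P_j$ from Lemma~\ref{lem:fiber}, in the open set where $\pi$ is smooth
and $\beta$ is regular and nonzero. Its vertical tangent space is
$\bigoplus_iT_{y_i}W_j$. Thus
\[
 \omega_{\mathbf I}(P_j)=\omega_0\prod_ip_{I_i}(y_i)
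\]
for one nonzero rational element $\omega_0$ of the fiber of $K_X+D$.
At a finite place, choose $\mathbf I$ so that the product is a unit.
At infinity, choose each $I_i$ to attain the maximum in \eqref{eq:plucker}.
Summing \eqref{eq:local} over the places gives
\[
 h_{K_X+D}(P_j)=-\sum_v\log\|\omega_0\|_v+O(1)
 \ge M\eps\log H_j-h_E(b_j)-O_M(1).
\]
The constant in \eqref{eq:base} is independent of $M$. For $M$ large, this
contradicts \eqref{eq:upper} as $j\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:curves}}
\begin{proof}
Suppose there are irreducible curves $W_j$ with sets $\Y_j$ of at least
$H_j^\eps$ smooth integer points, where $H_j\to\infty$. The curves are
geometrically integral, and $(\Y_j)$ is dense by B\'ezout's theorem.
An ellipsoid has no real point at infinity, so the normalization of $W_j$ has
at least two geometric points at infinity.

Shrink $B$ so that the complete normalized curves form a smooth projective
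family $\mathcal C\to B$, the coordinates extend to morphisms
$\mathcal C\to\mathbb P^1$, and their polar locus is finite \'etale over $B$.
Each fiber carries a nonzero differential with at most simple poles, all in
this locus.

Spread these data out over $\Z[1/N_0]$ for some fixed $N_0$. By
\eqref{eq:base}, the point $b_j$ reduces into $B$ modulo all but $O(\log H_j)$
primes. Choose such a prime $\ell_j\asymp H_j^{\eps/2}$. The fiber of
$\mathcal C$ has $O(\ell_j)$ points modulo $\ell_j$. Hence there is a subset
$\Y_j'\subset\Y_j$ of $\gg H_j^{\eps/2}$ points with a common reduction in
$\mathcal C$. These subsets again form a dense sequence.

Let $M\ge3$, and let $(X_0,D_0)$ be a model which equals the $M$th fiber power
of $\mathcal C$ over $B$. By Lemma~\ref{lem:positive} and \eqref{eq:base},
\begin{equation}\label{eq:hodge}
 h_{K_{X_0}+D_0}(P_j)\ge-C\log H_j-O_M(1)
\end{equation}
outside a proper closed subset, with $C$ independent of $M$.
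Let $\sigma:X\to X_0$ be a model which, over $B$ and away from $D_0$, is the
blowup of the small diagonal $y_1=\cdots=y_M$. Let $E$ be the corresponding
exceptional prime divisor. The diagonal has codimension $M-1$, so the
logarithmic ramification formula shows that
\[
 K_X+D-\sigma^*(K_{X_0}+D_0)-(M-2)E
\]
is effective. Apply Lemma~\ref{lem:fiber} to $(\Y_j')$, avoiding this divisor,
$E$, and the exceptional set of \eqref{eq:hodge}. Modulo $\ell_j$, the point
$P_j$ lies over $B$, off $D_0$, and on the diagonal. Thus
$h_E(P_j)\ge\log\ell_j-O_M(1)$, and
\[
 h_{K_X+D}(P_j)\ge\bigl((M-2)\eps/2-C\bigr)\log H_j-O_M(1).
\]
For large $M$, this contradicts \eqref{eq:upper}.
\end{proof}

\section{Proof of Theorem~\ref{thm:four}}\label{sec:four}
Let $d_1,\ldots,d_4,N\le H$ be positive integers, and put
\[
 \langle x,y\rangle=\sum_id_ix_iy_i,\qquad
 S=\{x\in\Z^4:\langle x,x\rangle=N\}.
\]
At each place we measure vectors in the orthonormal coordinates
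$\sqrt{d_i}\,x_i$. Thus
\[
 \|x\|_\infty=\langle x,x\rangle^{1/2},\qquad
 \|x\|_p=\max_i|d_i|_p^{1/2}|x_i|_p.
\]
Exterior powers carry the induced norms. For a nonzero rational vector or
bivector, let $\Ht(x)=\prod_v\|x\|_v$. This height is invariant under
rational scaling.

Suppose that rational bivectors $\xi,\xi'$ represent orthogonal planes in
$\Q^4$. Then $\xi'_{kl}=\pm c\,d_id_j\xi_{ij}$ for complementary pairs of
indices and some $c\in\Q^\times$. Consequently
$\|\xi'\|_v=|c^2d_1d_2d_3d_4|_v^{1/2}\|\xi\|_v$, and the product formula gives
\begin{equation}\label{eq:dual}
 \Ht(\xi')=\Ht(\xi).
\end{equation}

\begin{proposition}\label{prop:rectangle}
Let $x,x+u\in S$ with $u\ne0$. Then
\[
 \#\{w\ne0:x+w\in S,\ x+u+w\in S,\ \Ht(w)\le\Ht(u)\}\lesssim1.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
First let $F$ have frequencies in $S$, with coefficients $a_x$. Then
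\[
 \|F\|_4^4=\sum_{x,u,w}a_x\overline{a_{x+u}}\,\overline{a_{x+w}}\,a_{x+u+w}.
\]
The terms with $u=0$ or $w=0$ contribute at most $2\|a\|_2^4$. For the
others we take absolute values and, by symmetry, restrict to
$\Ht(w)\le\Ht(u)$ at the cost of a factor $2$. The map
$(x,w)\mapsto(x+w,-w)$ preserves this range and exchanges $|a_xa_{x+u}|$ with
$|a_{x+w}a_{x+w+u}|$. Cauchy--Schwarz and Proposition~\ref{prop:rectangle} give
\begin{equation}\label{eq:L4}
 \|F\|_4^4\lesssim\|a\|_2^4+\sum_{x,u}|a_xa_{x+u}|^2\ll\|F\|_2^4.
\end{equation}

On a general flat torus, the frequencies form a set
$\mathcal E=\{z\in\Z^4:Q_0(z)=\lambda^2\}$ for a fixed positive definite real
form $Q_0$. Consider the real vector space of pairs $(Q,t)$, where $Q$ is a
quadratic form equal to $t$ on $\mathcal E$. It is defined by integer linear
equations with coefficients $O(\lambda^2)$, so it has an integer basis of size
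$O(\lambda^{O(1)})$. Round a sufficiently large multiple of $(Q_0,\lambda^2)$
in this basis. We obtain an integral positive definite form of size
$O(\lambda^{O(1)})$ which is constant on $\mathcal E$. After completing squares
and clearing denominators, an injective linear map sends $\mathcal E$ into a
set $S$ as above, with $H\ll\lambda^{O(1)}$. This preserves additive relations,
so \eqref{eq:L4} holds on $\mathcal M$.

Finally, fix two coordinates of $z\in\mathcal E$ and apply
Proposition~\ref{prop:curves}. This gives $|\mathcal E|\lesssim\lambda^2$,
whence $\|F\|_\infty\lesssim\lambda\|F\|_2$. H\"older's inequality now yields
\eqref{eq:four} for every $p$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:rectangle}}
\begin{proof}
Put $z=x+w$. The four points lie in $S$ only if $\langle u,w\rangle=0$, so $w$
lies on the surface
\[
 \Sigma=\{w:\langle u,w\rangle=0,\ \langle x+w,x+w\rangle=N\}.
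\]
The integer
$G=\|u\wedge z\|_\infty^2=N\langle u,u\rangle-\langle u,x\rangle^2$
does not depend on $w$. The real points of $\Sigma$ form a sphere through the
origin, of radius $\|u\wedge z\|_\infty/\|u\|_\infty$. Hence
\begin{equation}\label{eq:radius}
 \|w\|_\infty\le2\|u\wedge z\|_\infty/\|u\|_\infty.
\end{equation}
We may therefore assume $G\ne0$. Then $\Sigma$ is a smooth quadric, and its
tangent plane $T$ at $w$ is the orthogonal complement of $u$ and $z$.

Let $\mathfrak N=d_1d_2d_3d_4\langle u,u\rangle G$. For $p\nmid\mathfrak N$ we have
$\|u\|_p=\|u\wedge z\|_p=1$. Write $w=qw'$, with $q\ge1$ and $w'$ primitive.
Divide the vectors $w$ into classes on which
\[
 r\le\|w\|_\infty<2r,\qquad q_0\le q<2q_0,\qquad
 \|w\|_p=r_p,\quad\|u\wedge z\|_p=g_p\quad(p\mid\mathfrak N),
\]
with $r,q_0$ dyadic. Each of the lists $(r_p)$ and $(g_p)$ is encoded by an
integer of size $H^{O(1)}$ whose prime factors divide $\mathfrak N$. By
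Rankin's trick there are $\lesssim1$ such integers, so it suffices to treat one
class.

Associate to $w$ the point $y=(w,q,w')$ of the variety
$\widetilde\Sigma=\{w\in\Sigma,\ w=qw'\}\subset\A^9$. Put
\begin{gather*}
 \Lambda=\{v\in\Z^4:\|v\|_p\le r_p,\ \|u\wedge v\|_p\le g_p
          \text{ for }p\mid\mathfrak N\}\times\Z\times\Z^4,\\
 K=\{(v,\dot q,\dot w'):\|v\|_\infty\le r,\ |\dot q|\le q_0,\
          \|\dot w'\|_\infty\le r/q_0\}.
\end{gather*}
The points of our class lie in $2K$ and in one coset of $\Lambda$.

Let $W\subset\widetilde\Sigma$ be irreducible. Suppose that a point $y$ of the
class is smooth on $W$ and that $T_yW$ projects onto $T$. We claim that
\begin{equation}\label{eq:claim}
 \Theta(y)\ll1.
\end{equation}
The kernel of the projection is zero or is spanned by $(0,q,-w')$. This vector
is primitive and has $K$-norm at least $1$. Let $v,v'$ be a basis of the image
of $T_yW\cap\Lambda$ in $T$. Since the central section of a symmetric convex
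body is the largest among parallel sections, Fubini's theorem gives
\begin{equation}\label{eq:fubini}
 \Theta(y)\ll r^2/\|v\wedge v'\|_\infty.
\end{equation}

For every prime $p$,
\begin{equation}\label{eq:padic}
 \|v\wedge v'\|_p\le\|w\|_p\|u\wedge z\|_p/\|u\|_p.
\end{equation}
Indeed, tangent vectors satisfy $v=\dot qw'+q\dot w'$, so $q$ divides
$v\wedge v'$. This proves \eqref{eq:padic} for $p\nmid\mathfrak N$.
For $p\mid\mathfrak N$, work in the orthonormal coordinates over
$\overline{\Q}_p$, and choose $k$ with $|u_k|_p=\|u\|_p$. If $\iota_k$ denotes
contraction with the $k$th coordinate, then
\[
 u_k\,v\wedge v'=v_k\,u\wedge v'-v_k'\,u\wedge v+\iota_k(u\wedge v\wedge v').
\]
By the definition of $\Lambda$, each term on the right has norm at most
$r_pg_p$. This proves \eqref{eq:padic} in the remaining case.

By \eqref{eq:dual}, $\Ht(v\wedge v')=\Ht(u\wedge z)$. Combining this with
\eqref{eq:padic}, \eqref{eq:radius} and $\Ht(w)\le\Ht(u)$, we find
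\[
 \|v\wedge v'\|_\infty
 \ge\|u\wedge z\|_\infty\prod_p\frac{\|u\|_p}{\|w\|_p}
 =\frac{\Ht(u)}{\Ht(w)}\,
   \frac{\|u\wedge z\|_\infty}{\|u\|_\infty}\,\|w\|_\infty
 \ge\frac{r^2}2.
\]
Together with \eqref{eq:fubini}, this proves \eqref{eq:claim}.

Split the class into $O(H^{9\eps})$ subsets whose differences lie in
$H^{-\eps}K$. For this smaller body, \eqref{eq:claim} becomes
$\Theta(y)\ll H^{-\eps}$. If $W$ has bounded degree and dominates $\Sigma$, its
singular points and the critical points of its projection lie in a proper
subvariety of bounded degree. Proposition~\ref{prop:covolume} gives the same
conclusion for the other points of a subset. Starting from the components of
$\widetilde\Sigma$ and repeating, we cover each subset by $O(1)$ varieties of
bounded degree which do not dominate $\Sigma$. The corresponding vectors $w$
lie on $O(1)$ curves of bounded degree in $\Sigma$.
Proposition~\ref{prop:curves} completes the proof.
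\end{proof}

\section{Proof of Theorem~\ref{thm:three}}\label{sec:three}
In this section $\lambda=\sqrt n$ is large and is the size parameter for
$\lesssim$. Let $S$ be the set of primitive vectors in $P_{3,n}$.
Proposition~\ref{prop:curves} gives $|P_{3,n}|\lesssim\lambda$, and shows that
each nonzero vector is a sum of two points of $P_{3,n}$ in $\lesssim1$ ways.
It follows that
\begin{equation}\label{eq:trivial}
 J_3(A)\lesssim|A|^4\qquad(A\subset S),
\end{equation}
and that $\lesssim\lambda^3$ zero-sum sextuples contain two opposite entries.

For $x\in S$, the lattice $L_x=\Z^3\cap x^\perp$ has covolume $\lambda$.
Its dual $L_x^*\supset L_x$ is the orthogonal projection of $\Z^3$, and is a
rotated copy of $\lambda^{-1}L_x$. A Gram matrix $G$ of $L_x$ has determinant
$n$. Its entries have greatest common divisor $1$, because $\mathbb F_p^3$
contains no totally isotropic plane.

For dyadic $\ell\ll\lambda^{1/2}$, let $A_\ell$ consist of the $x\in S$ for
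which the minimum of $L_x$ lies in $[\ell,2\ell)$. Apply Lemma~\ref{lem:pall}
to the forms $nX^2+mY^2$ with $m\le4\ell^2$ and sum over $m$. This gives
\begin{equation}\label{eq:Aell}
 |A_\ell|\lesssim\sum_{f^2\mid n}f\,\frac{\ell^2}{f^2}\lesssim\ell^2.
\end{equation}

A \emph{hexagon} is a sextuple in $A_\ell^6$ with sum zero and no two opposite
entries. Its entries are not all parallel. Its \emph{type} is $(q,D)$, where
$q$ is the greatest common divisor of the coordinates of all $x_i\times x_j$,
and $D\ge1$ is the power of $2$ with
\[
 n/(2D)<\max_{i,j}|x_i\times x_j|\le n/D.
\]
Fixing $i$ does not change the greatest common divisor, and changes the maximum
by a bounded factor. For positive integers $q$ and real $D\ge1$, put
\[
 g=\gcd(q,n),\qquad Q=qD,\qquad Q'=Q/g.
\]
Since $g\mid n$, the sum of $(Q')^{-3}$ over all types is $\lesssim1$.

\begin{proposition}\label{prop:caps}
For $x_0\in S$,
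\[
 \#\{x\in S:x\times x_0\equiv0\ (\mathrm{mod}\ q),\ |x\times x_0|\le n/D\}
 \lesssim1+\lambda g/Q^2.
\]
\end{proposition}

\begin{proposition}\label{prop:type}
If $\ell\ge\lambda^{3/8}$ and $Q\le\lambda^{1/3}$, then there are
$\lesssim\lambda^3(Q')^{-4}$ hexagons of type $(q,D)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
We show that $J_3(A_\ell)\lesssim\lambda^3$. For $\ell<\lambda^{3/8}$, this
follows from \eqref{eq:trivial} and \eqref{eq:Aell}. Otherwise, since
$A_\ell=-A_\ell$, it suffices to count hexagons. Those with $Q\le\lambda^{1/3}$
are covered by Proposition~\ref{prop:type}.

Let $Q>\lambda^{1/3}$. Four entries determine a hexagon up to $\lesssim1$
choices. Consider first the types with $\lambda g/Q^2\le\lambda^{1/2}$. Choose
two nonparallel entries in $\lesssim\lambda^2$ ways. The integer $q$ divides
their cross product, so there are $\lesssim1$ possible types.
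Proposition~\ref{prop:caps} leaves $\lesssim\lambda$ choices for two further
entries. For each of the other types, the same proposition bounds the number
of hexagons by
\[
 \lesssim\lambda(\lambda g/Q^2)^3=\lambda^4(QQ')^{-3}\le\lambda^3(Q')^{-3}.
\]
Summing over the types proves $J_3(A_\ell)\lesssim\lambda^3$.

The triangle inequality in $L^6$, applied over $\ell$ and over the possible
common divisors of the coordinates, gives
\begin{equation}\label{eq:J3}
 J_3(P_{3,n})\lesssim\lambda^3.
\end{equation}
Since $P_{3,4n}=2P_{3,n}$, we may assume that $4\nmid n$. If $P_{3,n}$ is
nonempty, Siegel's theorem then gives $|P_{3,n}|\gg_\eps\lambda^{1-\eps}$.
Thus \eqref{eq:J3} implies \eqref{eq:three}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:caps}}
\begin{proof}
We may assume $q\le n$, since otherwise $x=\pm x_0$. Every point counted
satisfies $\Z x+q\Z^3=\Z x_0+q\Z^3=:\Lambda$. This lattice has index $q^2$, and
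$x\cdot\Lambda=g\Z$. Hence $\Lambda\cap x^\perp$ has covolume $q^2\lambda/g$.
The points lie in two spherical caps of radius $O(\lambda/D)$. Cover these by
$O(1+\lambda^{1+2\eps}g/Q^2)$ balls of radius
$\lambda^{-\eps}(q^2\lambda/g)^{1/2}$. On each ball,
Proposition~\ref{prop:covolume} applies to the sphere with
$\Theta\ll\lambda^{-2\eps}$. It places the points on a curve of bounded degree,
and Proposition~\ref{prop:curves} counts them.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:type}}
Put
\[
 \rho=\lambda/Q\ge\lambda^{2/3},\qquad T=\rho^2/\lambda,\qquad
 Z=c_0\rho\ell/\lambda,
\]
where $c_0>0$ is a small absolute constant. Then $Z\ge1$. For $x\in A_\ell$, a
reduced basis of $L_x$ has lengths $O(\lambda/\ell)=o(\rho)$, and nonzero
vectors of $L_x^*$ have length at least $\lambda^{-5/8}>2/\rho$. Define
\[
 \mathcal H(x,\nu)=\#\{(v,\kappa)\in L_x\times L_x^*:
                |v|\le\rho,\ |\kappa+\nu v|\le1/\rho\}.
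\]
This function has period $1$ in $\nu$, and $1\le\mathcal H\ll T$.
Write $\|\cdot\|_\T$ for the distance to $\Z$. Call $\nu$ \emph{major} if
$\|b\nu\|_\T\le Z/\rho^2$ for some integer $1\le b\le Z$, and \emph{minor}
otherwise. The next lemma is proved in Section~\ref{sec:hessian}.

\begin{lemma}\label{lem:hessian}
We have
\[
 \sum_{x\in A_\ell}\int_{\{\nu\in\R/\Z\ \mathrm{minor}\}}
 \mathcal H(x,\nu)^3\,d\nu\lesssim\lambda.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:type}]
Let $J$ be the number of hexagons of type $(q,D)$. A \emph{cell} is the
intersection of a residue class modulo $q$ with a cube of a fixed grid of side
$\lambda/D$. At most $\lesssim Q^2$ cells meet $S$.

In a hexagon, $x_j$ lies within $O(\lambda/D)$ of $\pm x_i$. Also
$x_j\equiv cx_i\pmod q$ for some $c$ with $c^2\equiv1\pmod{q/g}$. Thus the
cell of one entry leaves $\lesssim g$ possibilities for the cell of any other.
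The cells of five entries determine that of the sixth up to $O(1)$ choices.
Hence $\lesssim Q^2g^4$ sextuples of cells occur.

For a hexagon $Y$, put
\[
 \tau(Y)=\#\Bigl\{(v_i)\in\prod_iL_{x_i}:\sum_iv_i=0,\ |v_i|\le2\rho\Bigr\}.
\]
In each sextuple of cells, write $x_i=x_i^0+qz_i$ and apply
Theorem~\ref{thm:tangent} in the variables $z_i$. This gives
$\sum_Y\tau(Y)^{-1}\lesssim Q^2g^4$. By Cauchy--Schwarz,
\begin{equation}\label{eq:CS}
 J^2\lesssim Q^2g^4\sum_Y\tau(Y).
\end{equation}

Call $\theta\in\T^3$ \emph{critical} for $x$ if
\begin{equation}\label{eq:critical}
 \theta\equiv\mu x+\xi\pmod{\Z^3},\qquad \xi\perp x,\quad|\xi|\le1/\rho.
\end{equation}
The parameters $\mu\in\R/\Z$ and $\xi$ are unique, and
$d\theta=\lambda\,d\mu\,d\xi$. Put $\nu(x,\theta)=q\mu$. For measurable
$E\subset\R/\Z$, the critical $\theta$ with $\nu(x,\theta)\in E$ have measure
$\pi|E|/T$.

Choose a nonnegative radial Schwartz function $\varphi$ on $\R^2$, at least $1$
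on the disk of radius $2$, whose Fourier transform is supported in the unit
disk. By Poisson summation, the sum
$\sum_{v\in L_x}\varphi(v/\rho)e^{2\pi i\theta\cdot v}$ is $O(T)$, and it
vanishes unless $\theta$ is critical for $x$. Therefore
\begin{equation}\label{eq:poisson}
 \tau(Y)\ll T^6\,|\{\theta:\theta\text{ is critical for }x_1,\ldots,x_6\}|.
\end{equation}
We divide the pairs $(Y,\theta)$ into two kinds.

\emph{Some $\nu(x_i,\theta)$ is major.}
Say $\nu=\nu(x_1,\theta)=a/b+\eta$, where $\gcd(a,b)=1$, $b\le Z$ and
$|b\eta|\le Z/\rho^2$. On $L_{x_j}$, the functional $w\mapsto x_1\cdot w$ has
content $\gcd(x_1\times x_j)$ and norm $|x_1\times x_j|/\lambda$. Hence the
functionals $\psi_j(w)=x_1\cdot w/q$ are integral, have no common factor, and
have largest norm $\asymp\rho$. Since $\theta$ is critical for both $x_1$ and $x_j$,
\begin{equation}\label{eq:psi}
 \|\nu\psi_j(w)\|_\T\le2|w|/\rho\qquad(w\in L_{x_j}).
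\end{equation}
For $w$ in a reduced basis, it follows that
\[
 \|a\psi_j(w)/b\|_\T\le|\eta\psi_j(w)|+2|w|/\rho
 \ll\frac{Z|w|}{b\rho}\ll\frac{c_0}b.
\]
If $c_0$ is small, $b$ divides every $\psi_j$, so $b=1$. Moreover
$|\eta\psi_j(w)|<1/2$ for these $w$, so \eqref{eq:psi} gives
$|\eta\psi_j(w)|\le2|w|/\rho$. A reduced basis is almost orthogonal. Choosing
$j$ with $\|\psi_j\|\asymp\rho$, we obtain $|\eta|\ll\rho^{-2}$. These pairs
therefore contribute $O(JT^5\rho^{-2})$ to the sum of \eqref{eq:poisson} over $Y$.

\emph{Every $\nu(x_i,\theta)$ is minor.}
Fix $\theta\in[0,1)^3$ and a cell $\sigma$. Let $\mathcal C_{\theta,\sigma}$ be
the set of $x\in A_\ell\cap\sigma$ for which $\theta$ is critical and
$\nu(x,\theta)$ is minor. For such $x$, write
\[
 x=x^0+qz,\qquad\theta-k=\mu x+\xi,\qquad y=x\times k,
\]
with $k\in\Z^3$ and $0\le\mu<1$. Then $|y-x\times\theta|\le Q$. Apply
Theorem~\ref{thm:tangent} to the points $(z,k,y)$, the equations
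$|x^0+qz|^2=n$ and $y=(x^0+qz)\times k$, and the body
\[
 \{(v,\dot k,\dot y):|v|\le C\rho,\ |\dot k|\le C\lambda,\
                    |\dot y-qv\times\theta|\le CQ\}.
\]
A tangent vector has $v\in L_x$ and $\dot y=qv\times k+x\times\dot k$, so
\[
 \dot y-qv\times\theta=x\times(\dot k+q\mu v)-qv\times\xi.
\]
The last term is $O(Q)$. Hence the projection $\kappa\in L_x^*$ of $\dot k$
satisfies $|\kappa+q\mu v|\ll1/\rho$. Each $\kappa$ has $O(1)$ lifts $\dot k$ in
the body. The tangent count is thus $O(\mathcal H(x,\nu(x,\theta)))$, and
$\sum_{x\in\mathcal C_{\theta,\sigma}}\mathcal H^{-1}\lesssim1$. By H\"older's
inequality,
\begin{equation}\label{eq:holder}
 |\mathcal C_{\theta,\sigma}|^4\lesssim
 \sum_{x\in\mathcal C_{\theta,\sigma}}\mathcal H(x,\nu(x,\theta))^3.
\end{equation}
Four entries determine a hexagon up to $\lesssim1$ choices, and each cell is
compatible with $\lesssim g$ others. For fixed $\theta$, the
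arithmetic-geometric mean inequality therefore bounds the number of hexagons
of the second kind by $\lesssim g^3\sum_\sigma|\mathcal C_{\theta,\sigma}|^4$.
Integrate \eqref{eq:holder} in $\theta$ and use Lemma~\ref{lem:hessian}. These
pairs contribute $\lesssim g^3T^5\lambda$.

Since $T=\lambda/Q^2$, substitution in \eqref{eq:CS} gives
\[
 J^2\lesssim Q^2g^4\bigl(J\lambda^3Q^{-8}+g^3\lambda^6Q^{-10}\bigr).
\]
Hence $J\lesssim\lambda^3(g^4Q^{-6}+g^{7/2}Q^{-4})\ll\lambda^3(Q')^{-4}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:hessian}}\label{sec:hessian}
\begin{proof}
The pairs $(x,\nu)$ with $\mathcal H\ll1$ contribute $\lesssim\lambda$. It
remains to treat $h\le\mathcal H<2h$, for dyadic $h\ll T$ larger than an
absolute constant. The lattice
\[
 \{(v/\rho,\rho(\kappa+\nu v)):v\in L_x,\ \kappa\in L_x^*\}
\]
is unimodular for the standard symplectic form, which here equals
$v\cdot\kappa'-v'\cdot\kappa$. It is therefore isometric to its dual, and its
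minima satisfy $s_1s_4\asymp s_2s_3\asymp1$. Consequently $s_1s_2\asymp1/h$.
Two independent vectors realizing $s_1,s_2$ have an integer symplectic product
of size $O(1/h)$, so that product is zero.

Use a basis of $L_x$ with Gram matrix $G$, and the dual basis of $L_x^*$.
Let $V$ and $U$ be the integer $2\times2$ matrices whose columns are the
$v$-components and the $\kappa$-components of these two vectors. Put
\[
 a=\det V,\qquad c=\det U,\qquad B=U\adj V.
\]
Changing a sign, we may assume $a\ge0$. The vanishing of the symplectic product
says that $B$ is symmetric. The entries of $B$, together with $a$ and $c$, are
the Pl\"ucker coordinates of the two vectors up to sign, so they are not all
zero. For an integer $t$ we have
\begin{equation}\label{eq:pencil}
 \det(XG+YB)=nX^2+tXY+acY^2,\qquad
 \Phi(\nu):=\det(U+\nu GV)=na\nu^2+t\nu+c.
\end{equation}
Put $m=t^2-4nac$. This is $n^2$ times the squared difference of the eigenvalues
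of $G^{-1/2}BG^{-1/2}$.

The $i$th columns of $G^{1/2}V$ and $G^{-1/2}(U+\nu GV)$ have lengths
$O(\rho s_i)$ and $O(s_i/\rho)$. Take the two determinants, and multiply the
second matrix by the adjugate of the first. This gives
\begin{equation}\label{eq:sizes}
 a\ll\frac Th,\qquad|\Phi(\nu)|\ll\frac1{Th},\qquad
 \|G^{-1/2}BG^{-1/2}+a\nu I\|\ll\frac1{\lambda h}.
\end{equation}
In particular, $0\le m\ll n/h^2$.

\emph{The case $m>0$.}
Replacing $\nu$ by $\nu+k$ and $U$ by $U-kGV$, with $k\in\Z$, translates
$\Phi$. We may therefore normalize $0\le t<2na$ if $a>0$, and $0\le c<|t|$ if
$a=0$, provided we let $\nu$ range over $\R$. For fixed $(a,t,c)$, the second
bound in \eqref{eq:sizes} confines $\nu$ to a set of measure
$O(1/(Th\sqrt m))$.

Let $f^2$ be the largest square dividing $n,t,ac$. Apply Lemma~\ref{lem:pall}
to \eqref{eq:pencil} and the determinant form on symmetric matrices.
The group $\mathrm{GL}_2(\Z)$ acts through a subgroup of finite index in the
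integral orthogonal group of this form. So there are $\lesssim f$ possible
classes of $G$. By the same lemma for sums of three squares, each class comes
from $\lesssim1$ points $x$.

We claim that, for each fixed $a$ and each $M\ge1$,
\begin{equation}\label{eq:sumf}
 \sum_{(t,c)\text{ normalized},\ 0<m\le M}f\lesssim M.
\end{equation}
Let $a>0$. Then $f^4\mid m$. The congruence $t^2\equiv m\pmod{4na}$ has
$\lesssim e$ solutions, where $e^2$ is the largest square dividing $m$ and
$4na$. Thus the sum is
\[
 \lesssim\sum_{f^2\mid n}\ \sum_{e^2\mid4na}
          \frac{feM}{\operatorname{lcm}(f^4,e^2)}\lesssim M.
\]
If $a=0$, then $m=t^2$ and $f^2\mid t$, and there are $|t|$ values of $c$.
This also gives \eqref{eq:sumf}.

There are $O(T/h)$ values of $a$. Summing over dyadic $M\ll n/h^2$, the total
measure of the pairs $(x,\nu)$ in this case is
\[
 \lesssim\frac Th\cdot\frac\lambda h\cdot\frac1{Th}=\frac\lambda{h^3},
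\]
as required.

\emph{The case $m=0$.}
Now $B=sG$, with $s\in\Z$ because the entries of $G$ have no common factor.
If $a=0$, then $\det B=0$ forces $B=0$, and $\Phi=c$ is a nonzero integer. This
contradicts \eqref{eq:sizes}. So $a\ge1$, and \eqref{eq:sizes} gives
$|a\nu+s|\ll(T/h)\rho^{-2}$. Since $\nu$ is minor, we must have $T/h\gg Z$.
Therefore
\begin{equation}\label{eq:hbound}
 h\ll\rho/\ell\le\lambda/\ell.
\end{equation}

Write $-s/a=j/b$ in lowest terms, and put $g_1=\gcd(b,n)$. We have $b\mid a$
and $c=naj^2/b^2\in\Z$, so $b^2/g_1$ divides $a$. Since
$\Phi(\nu)=na(\nu-j/b)^2$, the bounds \eqref{eq:sizes} imply
\[
 b/g_1\ll\bigl(T/(hg_1)\bigr)^{1/2},\qquad
 |\nu-j/b|\ll b^{-1}\bigl(g_1/(nTh)\bigr)^{1/2}.
\]
Sum over $j$ modulo $b$, over the integers $b/g_1$, and over $g_1\mid n$.
The possible $\nu$ have measure $\lesssim1/(\lambda h)$. By \eqref{eq:Aell} and
\eqref{eq:hbound}, this case contributes $\lesssim\ell^2h^2/\lambda\ll\lambda$.
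\end{proof}

\section{Applications}\label{sec:app}

\subsection{Energy and sumsets in dimension four}
\begin{corollary}
For all $A,B\subset P_{4,n}$ and $\eps>0$,
\[
 J_2(A)\le C_\eps n^\eps|A|^2,\qquad
 |A+B|\ge c_\eps n^{-\eps}|A||B|.
\]
\end{corollary}
\begin{proof}
The first bound is Theorem~\ref{thm:four} for $F=f_A$ and $p=4$. For the
second, Cauchy--Schwarz gives
$|A|^2|B|^2\le|A+B|\,\|f_Af_B\|_2^2\le|A+B|\,J_2(A)^{1/2}J_2(B)^{1/2}$.
\end{proof}

\subsection{Eigenfunctions and correlations in dimension three}
\begin{corollary}\label{cor:three}
Let $P=P_{3,n}$ be nonempty, and let $F$ have frequencies in $P$.
\begin{enumerate}
\item The bound \eqref{eq:conj} holds on $\T^3$ for every $p\ge12$.
\item If $\max_z|a_z|\le R|P|^{-1/2}\|F\|_2$, then
$\|F\|_6\le C_\eps R|P|^\eps\|F\|_2$. In particular, \eqref{eq:conj} holds for
all $p$ when the $|a_z|$ are equal.
\item For fixed $k\ge3$, we have $J_k(P)=|P|^{2k-3+o(1)}$ as $|P|\to\infty$.
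\end{enumerate}
\end{corollary}
\begin{proof}
The projection onto the eigenspace is convolution with $f_P$. By Young's
inequality and \eqref{eq:J3}, its norm from $L^{12/11}$ to $L^{12}$ is at most
$\|f_P\|_6\lesssim\lambda^{1/2}$. The $TT^*$ identity gives
$\|F\|_{12}\lesssim\lambda^{1/4}\|F\|_2$. Interpolating with
$\|F\|_\infty\lesssim\lambda^{1/2}\|F\|_2$ proves (1).

For (2), expand the sixth moment, as Xie and Zhang do on circles, to obtain
$\|F\|_6^6\le J_3(P)\max_z|a_z|^6$. Then apply Theorem~\ref{thm:three} and
interpolate.

For (3), we have $J_k(P)\le|P|^{2k-6}J_3(P)$. In the other direction, assume
$4\nmid n$. A sum of $k$ points takes $O_k(\lambda^3)$ values, so
$J_k(P)\gg_k|P|^{2k}\lambda^{-3}$, and Siegel's bound applies.
\end{proof}

\subsection{Lattice points in spherical caps}
The last corollary gives the upper bound expected in the cap problem studied by
Bourgain and Rudnick \cite{BR}.

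\begin{corollary}
For every $\eps>0$, a cap of radius $r$ on the sphere $|x|=\lambda=\sqrt n$ in
$\R^3$ contains at most $C_\eps\lambda^\eps(1+r^2/\lambda)$ lattice points.
\end{corollary}
\begin{proof}
The primitive points are counted by Proposition~\ref{prop:caps}, with $q=1$
and $D\asymp\max(1,\lambda/r)$. Points whose coordinates have greatest common
divisor $e$ rescale to primitive points in a cap of radius $r/e$ on the sphere
of radius $\lambda/e$. Sum over $e^2\mid n$.
\end{proof}

\end{document}
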